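\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{asu}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{font=\normalfont}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rW}{\mathrm{W}}
\newcommand{\rC}{\mathrm{C}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\rv}{\mathrm{v}}
\newcommand{\rc}{\mathrm{c}}
\newcommand{\rr}{\mathrm{r}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Qm}{Q_{\mathrm{m}}}
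\newcommand{\Qth}{Q_{\mathrm{th}}}
\newcommand{\qvs}{q_{\mathrm{vs}}}
\newcommand{\qac}{q_{\mathrm{ac}}}
\newcommand{\Sev}{S_{\mathrm{ev}}}
\newcommand{\Scd}{S_{\mathrm{cd}}}
\newcommand{\Sac}{S_{\mathrm{ac}}}
\newcommand{\Scr}{S_{\mathrm{cr}}}
\newcommand{\xs}{\xi_{\mathrm{s}}}
\newcommand{\Win}{W_{\mathrm{in}}}
\newcommand{\Wan}{W_{\mathrm{an}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\tv}{\tilde v}
\newcommand{\srd}{\,\mathrm{d}}
\DeclareMathOperator{\mdiv}{div}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\dist}{dist}
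\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Implosion in a moist compressible atmosphere]{Finite-time implosion for heat-conducting, compressible fluids coupled to moisture dynamics with phase changes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B44, 35Q35, 35Q86, 76N10}
\keywords{Finite-time blow-up; moist atmospheric flows; phase changes; compressible non-isothermal flows; self-similar profiles; Pick functions; maximal regularity.}

\begin{abstract}
The heat-conducting compressible Navier-Stokes equations coupled to the warm-cloud micro-physics of Hittmeir and Klein are shown to develop singularities in finite time from smooth data without vacuum.
Hence the known local strong solutions are in general not global, in contrast to the moist primitive equations.
The result allows for gravity, rigid walls, arbitrary viscosities and the Clausius-Clapeyron law.
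A smooth humid state without precipitation can be made to implode at any prescribed point by changing its density and velocity in an arbitrarily small ball, and rain is admissible if its fall speed vanishes at that point.
The density blows up like $(t_*-t+|x-x_*|)^{-\beta}$, with infinitely many possible exponents $\beta\in(1,2)$, while velocity, temperature and mixing ratios stay bounded.
Heat diffusion dominates near the singularity, so that the known isentropic implosions cannot be used.
The proof rests instead on analytic self-similar solutions of the isothermal Euler equations.
They are constructed without computer assistance by showing that a separatrix of the profile equation is a Pick function.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A basic question about any model of the moist atmosphere is whether its solutions exist for all time.
For warm clouds, a standard description goes back to Kessler \cite{Kes:69} and to Grabowski and Smolarkiewicz \cite{GS:96}.
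It distinguishes vapor, cloud water and rain water, which are converted into each other at rates containing non-differentiable switches.
Klein and Majda \cite{KM:06} made this closure the basis of a multiscale theory of deep convection, and Hittmeir and Klein \cite{HK:18} refined its thermodynamics.
As long as the wind is prescribed or obeys the incompressible primitive equations, the question has a positive answer for data of any size.
We refer to Coti Zelati, Huang, Kukavica, Temam and Ziane \cite{CZHKTZ:15} for one moisture variable, and to Hittmeir, Klein, Li and Titi \cite{HKLT:17,HKLT:20,HKLT:23} for the three water species.
The results on the primitive equations build on the theorem of Cao and Titi \cite{CT:07}.

The model of \cite{HK:18}, however, is compressible.
Let $\rho_\rd$ be the density of dry air, $u$ the velocity, $T$ the temperature and $q_\rv$, $q_\rc$, $q_\rr$ the mixing ratios of vapor, cloud water and rain water, and put $\rD_t=\del_t+u\cdot\nabla$.
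With viscosity and diffusion included as in \cite{DKLT:25}, the equations are
\begin{equation}\label{eq:model}
\left\{
\begin{aligned}
\rD_t\rho_\rd+\rho_\rd\mdiv u&=0,\\
\rho_\rd\Qm\rD_tu-\rL u+\nabla p&=\rho_\rd q_\rr V_\rr\del_zu-\rho_\rd\Qm g\e_3,\\
\Qth\rD_tT-\kappa\Delta T&=c_1q_\rr V_\rr\del_zT-(R_\rd+R_\rv q_\rv)T\mdiv u-(Q_1T+Q_2)(\Sev-\Scd),\\
\rD_tq_\rv-\Delta q_\rv&=\Sev-\Scd,\\
\rD_tq_\rc-\Delta q_\rc&=\Scd-\Sac-\Scr,\\
\rD_tq_\rr-\Delta q_\rr&=\del_z(q_\rr V_\rr)+q_\rr V_\rr\del_z\log\rho_\rd+\Sac+\Scr-\Sev,\\
p&=\rho_\rd(R_\rd+R_\rv q_\rv)T.
\end{aligned}
\right.
\end{equation}
The coefficients and source terms are specified in Section~\ref{sec:model}.
Doppler, Klein, Liu and Titi \cite{DKLT:25} proved that \eqref{eq:model} is locally well-posed in $\rH^2$.
Brandt, Hieber, Ma and Z\"ochling \cite{BHMZ:25} obtained local strong solutions for large data in the $\rL^p$-$\rL^q$-setting, as well as solutions on any prescribed interval $[0,\tau]$ for data close to an equilibrium.
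A hydrostatic version near constant equilibria was treated by Ma and Z\"ochling \cite{MZ:26}.
These works leave open whether large solutions of \eqref{eq:model} are global.

We show that they need not be.
There are smooth data with strictly positive density and temperature for which the density becomes infinite at a single point $x_*$ at a finite time $t_*$.
All other unknowns remain bounded, and the temperature and the mixing ratios even remain H\"older continuous.
Such data are found arbitrarily close to any smooth humid state without precipitation, if $(\log\rho_\rd,u)$ is measured in $\rH^{1,q}$ with $q<3$.

Smooth implosions of viscous gases were discovered by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS:22a,MRRS:22b}, who considered barotropic flows with adiabatic exponent larger than one.
Their result was extended to diatomic gases by Buckmaster, Cao-Labora and G\'omez-Serrano \cite{BCG:25}, to non-radial data by Cao-Labora, G\'omez-Serrano, Shi and Staffilani \cite{CGSS:23}, and to monatomic gases by Shao, Wang, Wei and Zhang \cite{SWWZ:25}.
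Very recently, Gu and Huang \cite{GH:26} constructed radial implosions for the Navier-Stokes-Fourier system on $\R^3$.
All these solutions follow an isentropic Euler flow, along which velocity and sound speed become unbounded.
Heat conduction is a perturbation in \cite{GH:26}, because the thermal diffusivity there is inversely proportional to the density.

This mechanism is not available for \eqref{eq:model}, where the diffusivity $\kappa/\Qth$ does not depend on the density.
The above implosions take place on lengths much smaller than $(t_*-t)^{1/2}$, and on such lengths diffusion is the leading term of the temperature equation.
We use this fact to show that $T$ and the mixing ratios become asymptotically constant near the singularity.
The collapse is then governed by the \emph{isothermal} Euler equations, with a sound speed that is selected by the solution.
Self-similar isothermal flows with unbounded density were found by Jenssen and Tsikkou \cite{JT:20} as weak solutions.
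For a viscous problem, one needs a profile that is smooth across the sonic sphere and whose density grows faster than $(t_*-t)^{-1}$.

We construct infinitely many such profiles.
As in \cite{MRRS:22a,BCG:25}, they lie between consecutive resonances at the sonic point.
The decisive sign conditions are verified with the help of a computer in \cite{MRRS:22a,BCG:25,SWWZ:25}.
Here the sign follows from the fact that a separatrix of the profile equation maps the complex upper half-plane into itself, an argument which appears to be new in this context.
In passing from the profile to a solution, we follow the general scheme of \cite{MRRS:22b}: high derivatives are damped, viscosity is a decaying perturbation, and finitely many unstable modes are removed by Brouwer's theorem.
Weighted estimates without radial symmetry, similar to ours, appear in \cite{CGSS:23,CCSV:24}.
The dominant diffusion, the switches and the walls are handled by maximal regularity and by the Lagrangian formulation of \cite{BHMZ:25}.

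The plan of the article is the following.
Section~\ref{sec:model} completes the description of the model, and Section~\ref{sec:main} contains the main results.
Local well-posedness and interior regularity are discussed in Section~\ref{sec:lagrange}.
The profiles are constructed in Section~\ref{sec:profiles}, and the linearization around them is studied in Section~\ref{sec:linear}.
The blow-up result is proved in Section~\ref{sec:blowup}.

\section{Description of the Model}\label{sec:model}

We work in the horizontally periodic layer $\Omega=(\R/\mathbb{Z})^2\times(0,1)$ with vertical coordinate $z$.
The Lam\'e operator is $\rL u=\mu\Delta u+(\mu+\lambda)\nabla\mdiv u$, where $\mu>0$ and $2\mu+\lambda>0$.
We have $\Qm=1+q_\rv+q_\rc+q_\rr$, and the heat capacity $\Qth$ is an affine function of the mixing ratios which is positive whenever these are non-negative.
The sedimentation velocity $V_\rr\in\rC^\infty([0,\infty)\times\overline\Omega)$ is given.
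Evaporation, condensation, auto-conversion and collection are described by
\begin{align*}
\Sev&=c_{\mathrm{ev}}T\frac{R_\rd+R_\rv q_\rv}{\Qm}(\qvs-q_\rv)^+q_\rr, &
\Scd&=c_{\mathrm{cd}}(q_\rv-\qvs)q_\rc+c_{\mathrm{cn}}(q_\rv-\qvs)^+q_{\mathrm{cn}},\\
\Sac&=c_{\mathrm{ac}}(q_\rc-\qac)^+, & \Scr&=c_{\mathrm{cr}}q_\rc q_\rr.
\end{align*}
The saturation mixing ratio $\qvs=\qvs(p,T)$ is non-negative, bounded and Lipschitz continuous.
The constants $g$, $Q_1$, $Q_2$ are arbitrary real numbers, and all remaining constants are positive.
Writing $h=(T,q_\rv,q_\rc,q_\rr)$, we impose the conditions of \cite{BHMZ:25}, namely
\begin{equation}\label{eq:bc}
u=0\ \text{ and }\ \del_zh=0\ \text{ on }\del\Omega,\qquad (\rho_\rd,u,h)(0)=(\rho_{\rd,0},u_0,h_0).
\end{equation}

It is convenient to introduce
\[
\sigma=\log\rho_\rd,\qquad \Pi(h)=(R_\rd+R_\rv q_\rv)T,\qquad \Theta(h)=\frac{\Pi(h)}{\Qm},\qquad b=\frac{q_\rr V_\rr}{\Qm}.
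\]
Thus $\Theta^{1/2}$ is the isothermal sound speed of moist air.
Let $\cO\subset\R^4$ be the open set on which $T$, $\Pi$, $\Qm$ and $\Qth$ are positive.
For $h\in\cO$, the system \eqref{eq:model} has the form
\begin{equation}\label{eq:system}
\left\{
\begin{aligned}
\rD_t\sigma+\mdiv u&=0,\\
\rD_tu+\Theta(h)\nabla\sigma-\frac{\e^{-\sigma}}{\Qm}\rL u&=b\,\del_zu-\frac{\nabla\Pi(h)}{\Qm}-g\e_3,\\
\del_th_i-\kappa_i(h)\Delta h_i+(u-b_i\e_3)\cdot\nabla h_i&=G_i\cdot\nabla(\sigma,u)+S_i,\qquad i=1,\dots,4.
\end{aligned}
\right.
\end{equation}
Here $\kappa_i>0$ is smooth, and $b_i$, $G_i$ are smooth functions of $(t,x,h)$.
The functions $S_i(t,x,\sigma,h)$ are locally Lipschitz continuous.
For $t\le1$ and $h$ in a compact subset of $\cO$, they are bounded uniformly in $\sigma\in\R$.

\section{Main Results}\label{sec:main}

For an open set $O$ and a time $\tau>0$ that will be clear from the context, we put
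\[
\E_p(O)=\rH^{1,p}(0,\tau;\rL^p(O))\cap\rL^p(0,\tau;\rH^{2,p}(O)).
\]
By a \emph{strong solution} on $[0,\tau]$ we mean a solution with $\sigma\in\rC([0,\tau];\rH^{1,8}(\Omega))$, $(u,h)\in\E_8(\Omega)$ and $h\in\cO$ on $[0,\tau]\times\overline\Omega$.
This corresponds to the choice $p=q=8$ in \cite{BHMZ:25}.
The difference $x-x_*$ of two points of $\Omega$ is understood in the period cell centered at $x_*$.
We write $f\simeq f'$ if $f/f'$ lies between two positive constants.

For $t<0$, the pair $\rho=(-t)^{-\beta}\e^{\Sigma(x/(-t))}$, $u=U(x/(-t))$ solves the Euler equations with pressure $p=\rho$ if and only if
\begin{equation}\label{eq:profile}
(\xi+U)\cdot\nabla\Sigma+\mdiv U+\beta=0,\qquad(\xi+U)\cdot\nabla U+\nabla\Sigma=0,\qquad\xi\in\R^3.
\end{equation}
The following solutions of \eqref{eq:profile} describe the singularity.

\begin{thm}[Analytic isothermal profiles]\label{thm:profiles}
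For $k\ge7$, let
\[
\beta(k)=2-\frac{2}{k^{1/2}+k^{-1/2}-1}\in(1,2).
\]
For every odd $n\ge7$, there is $k\in(n,n+1)$ such that \eqref{eq:profile} with $\beta=\beta(k)$ has a radially symmetric, real analytic solution $(\Sigma,U)$ on $\R^3$.
For some $\theta\in(0,1)$ and all $j\ge1$, it satisfies
\begin{equation}\label{eq:profile bounds}
\Id+\nabla U\ge\theta\Id,\qquad |U|+\bigl|\Sigma+\beta\log(1+|\xi|)\bigr|\le C,\qquad|\nabla^j(\Sigma,U)|\le C_j(1+|\xi|)^{-j}.
\end{equation}
\end{thm}

The first of these exponents lies between $1.01$ and $1.09$, and they increase to $2$ as $n\to\infty$.
We next describe the states which will be made to implode.

\begin{asu}\label{asu}
The functions $\rho^\circ>0$, $u^\circ$ and $h_0=(T_0,q_{\rv,0},q_{\rc,0},q_{\rr,0})$ are smooth on $\overline\Omega$, satisfy the boundary conditions in \eqref{eq:bc}, and $T_0>0$, $q_{j,0}\ge0$.
Moreover, $x_*\in\Omega$ is a point with the following properties.
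\begin{enumerate}[(i)]
\item There are $p_0,\eps_0>0$ such that on the set $\{p\ge p_0,\ |T-T_0(x_*)|\le\eps_0\}$, the function $\qvs$ is smooth, each derivative $(p\del_p)^i\del_T^j\qvs$ is bounded, and $|\qvs-q_{\rv,0}(x_*)|\ge2\eps_0$.
\item Either $q_{\rr,0}\equiv0$ and $q_{\rc,0}<\qac$ on $\overline\Omega$, or $V_\rr(\cdot,x_*)\equiv0$ and $q_{\rc,0}(x_*)\ne\qac$.
\end{enumerate}
\end{asu}

Condition (i) only concerns large pressures, so the state may contain saturated and unsaturated regions.
Suppose that $\qvs\equiv0$, or that $\qvs$ is given for large $p$ by the Clausius-Clapeyron expression $\frac{R_\rd}{R_\rv}\frac{e_{\mathrm s}(T)}{p-e_{\mathrm s}(T)}$ with smooth $e_{\mathrm s}$.
Then (i) holds whenever $q_{\rv,0}(x_*)>0$.
The first alternative in (ii) is the non-precipitating regime, in which $V_\rr$ is arbitrary.
The second one allows all mixing ratios to be strictly positive.

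\begin{thm}[Finite-time implosion]\label{thm:main}
Let Assumption~\ref{asu} hold, and let $(\beta,\Sigma,U)$ be any of the profiles from Theorem~\ref{thm:profiles}.
There is $C_0>0$ such that for every $\eps\in(0,1)$, one can find $\rho_{\rd,0},u_0\in\rC^\infty(\overline\Omega)$ with $\rho_{\rd,0}>0$, which agree with $\rho^\circ,u^\circ$ outside $B_\eps(x_*)$ and satisfy
\begin{equation}\label{eq:data bounds}
\rho_{\rd,0}\le\frac{C_0\,\eps^\beta}{|x-x_*|^\beta},\qquad|u_0|\le C_0,\qquad|\nabla\log\rho_{\rd,0}|+|\nabla u_0|\le\frac{C_0}{|x-x_*|}\qquad\text{in }B_\eps(x_*),
\end{equation}
such that the strong solution of \eqref{eq:model}, \eqref{eq:bc} has a maximal time of existence $t_*<\eps$.
Furthermore, the following holds.
\begin{enumerate}[(i)]
\item The function $h$ is H\"older continuous on $[0,t_*]\times\overline\Omega$, with $|h-h_0|\le\eps$, $T>0$ and $q_j\ge0$.
\item Let $c_*=\Theta(h(t_*,x_*))^{1/2}$ and $\xi=\frac{x-x_*}{c_*(t_*-t)}$. There are $K,C,\alpha>0$ such that on $[0,t_*)\times\Omega$,
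\[
\Bigl|\log\frac{(t_*-t)^\beta\rho_\rd(t,x)}{K}-\Sigma(\xi)\Bigr|+|u(t,x)-c_*U(\xi)|\le C\bigl(t_*-t+|x-x_*|\bigr)^\alpha.
\]
In particular, $u$ is bounded and $\rho_\rd(t,x)\simeq(t_*-t+|x-x_*|)^{-\beta}$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
Let $1\le q<3$.
\begin{enumerate}[(i)]
\item Under Assumption~\ref{asu}, there are smooth data $(\rho^{(i)}_{\rd,0},u^{(i)}_0,h_0)$ whose life spans tend to zero and for which $(\log\rho^{(i)}_{\rd,0},u_0^{(i)})\to(\log\rho^\circ,u^\circ)$ in $\rH^{1,q}(\Omega)$ and $\rho^{(i)}_{\rd,0}\to\rho^\circ$ in $\rL^2(\Omega)$.
\item Let $g=0$, $\qvs\equiv0$, $\qac=1$ and $\bar\rho_\rd,\bar T>0$. The equilibrium $(\bar\rho_\rd,0,\bar T,0,1,0)$ of \cite[Thm.~3.2]{BHMZ:25} is a limit of smooth data whose life spans tend to zero, with density and velocity converging as in \textup{(i)} and $h_0$ converging in $\rC^\infty(\overline\Omega)$.
\item Under Assumption~\ref{asu}, there is a family of data with strictly positive mixing ratios, such that $(\log\rho_{\rd,0},u_0,\log T_0,q_{j,0})$ is bounded in $\rC^\infty(\overline\Omega)$, for which the densities of the solutions have no common upper bound before time one.
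\end{enumerate}
\end{cor}

\begin{rem}
The theorem has two limitations.
First, the term $\rho_\rd q_\rr V_\rr\del_zu$ scales like the convective term, and Assumption~\ref{asu}(ii) makes $q_\rr V_\rr$ vanish at $x_*$.
We do not prove blow-up when rain falls through $x_*$ with non-zero speed; for this case we only have Corollary~\ref{cor}(iii).
Second, the data are selected from a finite-dimensional family, and no claim is made that the singularity is stable.
\end{rem}

\section{The Model in Lagrangian Coordinates}\label{sec:lagrange}

We first state the parabolic estimates that will be used, see \cite[Sec.~2]{DHP:07} and, for the local version, \cite[Ch.~IV, \S10]{LSU:68}.
Let $\tau\le1$, and let $f$ solve $\del_tf-\cA:\nabla^2f+\cB\nabla f=F$ in $(0,\tau)\times\Omega$ with $f(0)=0$, where $\cA$ is H\"older continuous and $\cB$ is bounded.
Suppose that the principal part is a positive multiple of $\Delta$ with Neumann conditions, or a positive multiple of $\rL$ with Dirichlet conditions, or that it is strongly elliptic and $f$ has compact support in $\Omega$.
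Then, for $p,q\in(1,\infty)$,
\begin{equation}\label{eq:maxreg}
\|\del_tf\|_{\rL^p(0,\tau;\rL^q)}+\|f\|_{\rL^p(0,\tau;\rH^{2,q})}\le C\|F\|_{\rL^p(0,\tau;\rL^q)}.
\end{equation}
The constant depends on the coefficients only through the ellipticity and the norms just mentioned, and it does not depend on $\tau$.
For $p=q=8$, one may add compatible initial data in $\rW^{7/4,8}$ and Neumann data in $\rW^{7/16,8}(0,\tau;\rL^8(\del\Omega))\cap\rL^8(0,\tau;\rW^{7/8,8}(\del\Omega))$.
Moreover, $\E_8\hookrightarrow\rC([0,\tau];\rW^{7/4,8})\hookrightarrow\rL^\infty(0,\tau;\rW^{1,\infty})$, uniformly in $\tau$ for functions vanishing at $t=0$.
The local version of \eqref{eq:maxreg} bounds $f$ in $\E_8\cap\rL^\infty(\rW^{1,\infty})$ on a cylinder by the $\rL^8$-norms of $F$ and $f$ on a larger one and the $\rC^2$-norm of the initial value.

Let $v=(u,h)$, let $X$ be the flow of $u$, and denote composition with $X$ by a tilde.
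With $J=\nabla X$, we have
\[
X(t,y)=y+\int_0^t\tilde u(t',y)\srd t',\qquad\tilde\sigma=\sigma_0-\log\det J.
\]
By the chain rule, \eqref{eq:system} becomes
\begin{equation}\label{eq:lagrange}
\del_t\tv-\cA:\nabla^2\tv=(\cB_1\nabla\tv+\cB_2)\nabla J+\cB_3\nabla\tv+\cB_4\nabla\sigma_0+\cB_5,
\end{equation}
with $\tilde u=0$ and $\del_3\tilde h=((\Id-J^{-\top})\nabla\tilde h)_3$ on $\del\Omega$.
The coefficients are functions of $(t,X,J,\sigma_0,\tv)$.
They are smooth, except for $\cB_5$, which contains the $S_i$ and is locally Lipschitz continuous.
The operator $\cA:\nabla^2$ is strongly elliptic, and at $t=0$ it equals $\operatorname{diag}(\e^{-\sigma_0}\Qm^{-1}\rL,\kappa_i\Delta)$.

The next result is essentially \cite[Thm.~3.1]{BHMZ:25}.
That theorem is stated for normalized constants and strictly positive mixing ratios, and we also need continuous dependence, so we recall the argument.
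Let $\mathrm X_\gamma$ be the set of all $(\sigma_0,v_0)\in\rH^{1,8}\times\rW^{7/4,8}$ which satisfy the boundary conditions and $h_0(\overline\Omega)\subset\cO$.

\begin{prop}\label{prop:local}
For data in $\mathrm X_\gamma$, there is a unique maximal strong solution on an interval $[0,t_{\max})$.
If it stays bounded in $\mathrm X_\gamma$ and $h$ stays in a compact subset of $\cO$, then $t_{\max}=\infty$.
For $\tau<t_{\max}$, solutions with nearby data exist on $[0,\tau]$ and depend continuously on the data in $\rC([0,\tau];\mathrm X_\gamma)$.
Non-negativity of the three mixing ratios is preserved.
If $q_{\rr,0}\equiv0$, then $q_\rr\equiv0$ as long as $q_\rc\le\qac$.
\end{prop}

\begin{proof}
Consider a bounded set of functions $\tv\in\E_8(\Omega)$ with $\tv(0)=v_0$.
The maps
\[
\tv\mapsto\tv-v_0\in\rL^\infty(0,\tau;\rW^{1,\infty}),\qquad\tv\mapsto J-\Id\in\rC^{1/2}([0,\tau];\rH^{1,8})
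\]
are bounded and Lipschitz continuous on this set, with constants $O(\tau^\vartheta)$ for some $\vartheta>0$.
For the first map, this follows by interpolation between $\rL^8$ and $\rW^{7/4,8}$, and for the second from H\"older's inequality in time.
Hence the right-hand side of \eqref{eq:lagrange} is bounded and Lipschitz continuous with values in $\rL^\infty(0,\tau;\rL^8)$, and $\cA-\cA|_{t=0}$ has size and Lipschitz constant $O(\tau^\vartheta)$ in $\rL^\infty$.
Since $7/16<1/2$, functions in $\rC^{1/2}([0,\tau];\rH^{1,8})$ are multipliers on the space of Neumann data.
By \eqref{eq:maxreg} for the operator frozen at $t=0$, the problem \eqref{eq:lagrange} is therefore the fixed point equation of a contraction.
The admissible $\tau$ depends only on the norm of the data and on a compact subset of $\cO$ containing $h_0(\overline\Omega)$, and the fixed point depends continuously on the data.
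For small $\tau$, the map $X(t,\cdot)$ is an $\rH^{2,8}$-diffeomorphism of $\overline\Omega$.
Transforming back and iterating yields the first three assertions.

The equations for $q_\rc$ and $q_\rr$ can be read as linear equations with bounded drift, a potential in $\rL^\infty(0,\tau;\rL^8)$, and the non-negative sources $c_{\mathrm{cn}}(q_\rv-\qvs)^+q_{\mathrm{cn}}$ and $\Sac$, respectively.
Testing with the negative parts gives $q_\rc,q_\rr\ge0$, and testing with $q_\rr$ gives the last assertion.
Finally, $\Sev-\Scd\ge0$ where $q_\rv<0$, so that $q_\rv\ge0$ as well.
\end{proof}

The switches limit the regularity of solutions, but they cause no loss at high density near $x_*$.
Indeed, $\del_\sigma$ acts on $\qvs$ as $p\del_p$.
After decreasing $\eps_0$, Assumption~\ref{asu} thus provides $\sigma_*\in\R$ such that, for $t\le1$, the $S_i$ are smooth with bounded derivatives on
\[
\cK=\{(\sigma,h):\sigma\ge\sigma_*,\ |h-h_0(x_*)|\le\eps_0\}\subset\R\times\cO.
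\]

\begin{lem}\label{lem:interior}
Let $O'\Subset O\Subset\Omega$ be open, and consider a strong solution on $[0,\tau]$, $\tau\le1$, with smooth data.
Suppose that $(\sigma,h)\in\cK$ and $4\tau|u|\le\dist(O',\del O)$ on $[0,\tau]\times O$.
Then all spatial derivatives of $(\sigma,v)$ are bounded on $[0,\tau]\times O'$.
The bounds depend only on $O$, $O'$, the $\rC^j(\overline O)$-norms of the data, and the norm of $v$ in $\E_8(O)\cap\rL^\infty(0,\tau;\rW^{1,\infty}(O))$.
\end{lem}

\begin{proof}
Let $O''$ be the neighborhood of $O'$ of radius $\frac12\dist(O',\del O)$.
Trajectories starting in $O''$ remain in $O$, and those meeting $O'$ start in a fixed compact subset of $O''$.
It thus suffices to estimate $\tv$ and $J$ locally in $O''$.
From $\del_tJ=(\nabla u\circ X)J$ and Gronwall's inequality, we obtain bounds on $O''$ for $J^{\pm1}$ in $\rL^\infty$, for $J$ in $\rL^\infty(\rH^{1,8})$, and for $\tv$ in $\E_8\cap\rL^\infty(\rW^{1,\infty})$.
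In particular, $\cA$ is H\"older continuous.

Suppose that $\nabla^i\tv$ is locally bounded in $\E_4$ for $i\le j$, which is true for $j=0$.
Then $\tv$, $J$ and all coefficients of \eqref{eq:lagrange} are locally bounded in $\rL^\infty(\rH^{j+1,4})$.
Let $D$ be a difference quotient of a spatial derivative of order $j$, and let $\chi\in\rC_c^\infty(O'')$.
Then
\[
(\del_t-\cA:\nabla^2)(\chi D\tv)=(\cB_1\nabla\tv+\cB_2)\,\chi D\nabla J+F.
\]
The term $F$ contains the commutators with $\chi$ and $\chi D(\cB_3\nabla\tv+\cB_4\nabla\sigma_0+\cB_5)$, which are bounded in $\rL^4(\rL^4)$.
Its remaining summands arise from distributing at most $j$ derivatives over two factors.
One factor, such as $\nabla J$ or a difference quotient of $\cA$, is bounded in $\rL^\infty(\rH^{j,4})$, and the other, such as $\nabla^2\tv$, in $\rL^4(\rH^{j,4})$.
For $j\ge1$, the space $\rH^{j,4}$ is an algebra, while for $j=0$ both factors are bounded in $\rL^8(\rL^8)$.
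Hence $F$ is bounded in $\rL^4(\rL^4)$.

Let $\Lambda(t)$ be the fourth power of the $\E_4$-norm of $\chi D\tv$ on $(0,t)$.
Since $D\nabla J=\int_0^tD\nabla^2\tilde u$, the estimate \eqref{eq:maxreg}, applied after subtracting the smooth initial value, gives $\Lambda(t)\le C+C\int_0^t\Lambda$.
So $\Lambda$ is bounded independently of the increment in $D$, and the induction is complete.
\end{proof}

\section{Self-Similar Isothermal Profiles}\label{sec:profiles}

In this section we prove Theorem~\ref{thm:profiles}.
We look for solutions with $\xi+U(\xi)=W(|\xi|)\xi/|\xi|$, and we now use $\xi$ for the scalar radial variable.
For $k\ge7$ and $\beta=\beta(k)$, put
\[
\xs=k^{1/2}+k^{-1/2}-1>2,\qquad a=(3-\beta)^{1/2}=(1+2/\xs)^{1/2}>1.
\]
Then \eqref{eq:profile} reduces to $\Sigma'=W(1-W')$ and
\begin{equation}\label{eq:ode}
W'=\cF(\xi,W)\coloneqq\frac{W^2+2W/\xi-a^2}{W^2-1}=1+\frac{2(W/\xi-1/\xs)}{W^2-1}.
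\end{equation}
A smooth solution can cross $W=1$ only at the sonic point $\xi=\xs$.

We will use the theorem of Briot and Bouquet, see \cite[Ch.~11]{Hil:76}.
If $G$ is holomorphic near $(0,Z_0)$, $G(0,Z_0)=0$ and $\del_ZG(0,Z_0)$ is not a positive integer, then $xZ'=G(x,Z)$ has exactly one holomorphic solution with $Z(0)=Z_0$.
This solution depends holomorphically on parameters.

\subsection{The sonic point and two real solutions}

Put $\zeta=\xi-\xs$ and $W=1+\zeta Z$.
Then \eqref{eq:ode} becomes
\begin{equation}\label{eq:Z}
\zeta Z'=\cG(\zeta,Z)\coloneqq1-Z+\frac{2(\xs Z-1)}{\xs(\xs+\zeta)Z(2+\zeta Z)},\qquad\cG(0,Z)=-\frac{(Z-Z_-)(Z-Z_+)}{Z},
\end{equation}
where $Z_\pm=k^{\pm1/2}/\xs$.
Note that $\del_Z\cG(0,Z_-)=k-1$.
We call a complex solution on a ray ending at $\xs$ \emph{slow} if $Z\to Z_-$ as $\zeta\to0$.
Powers $\zeta^k$ are taken with $0\le\arg\zeta\le\pi$.

\begin{lem}\label{lem:sonic}
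\begin{enumerate}[(i)]
\item A real solution for which $Z$ stays in a compact subset of $(0,Z_+)$ as $\zeta\to0$ is slow.
\item A slow solution on the ray $\zeta>0$ continues analytically to a punctured closed upper half-disc around $\xs$, and $Z=Z_-+O(\zeta)$ there.
\item Two slow solutions on the same ray or half-disc satisfy $W_1-W_2=C\zeta^k(1+O(\zeta))$, where $C=0$ only if $W_1=W_2$. If both depend continuously on $k$ away from $\zeta=0$, then so does $C$.
\item If $k$ is not an integer, there is a real slow solution $\Wan$ which is analytic at $\xs$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (i) holds because $\cG(0,Z)$ has the sign of $Z-Z_-$ on $(0,Z_+)$, while $\log|\zeta|\to-\infty$.
As long as $\zeta$ and $Z-Z_-$ are small, \eqref{eq:Z} gives $|\zeta|\frac{\rd}{\rd|\zeta|}|Z-Z_-|\ge2|Z-Z_-|-C|\zeta|$ along rays.
If both are sufficiently small at $\zeta_1$, it follows that
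\begin{equation}\label{eq:slow}
|Z(\zeta)-Z_-|\le|\zeta/\zeta_1|^2\,|Z(\zeta_1)-Z_-|+C|\zeta|
\end{equation}
between $0$ and $\zeta_1$, locally uniformly in $k$.
Along circles, the angular derivative of $Z$ is bounded by $C(|Z-Z_-|+|\zeta|)$.
Thus \eqref{eq:slow} and Gronwall's inequality yield (ii).
By \eqref{eq:Z} and \eqref{eq:slow}, the difference of two slow solutions solves $(W_1-W_2)'=(k/\zeta+O(1))(W_1-W_2)$.
For continuous families, the $O(1)$ is locally uniform in $k$, so that $\zeta^{-k}(W_1-W_2)$ converges locally uniformly in $k$.
This proves (iii).
Assertion (iv) is the theorem of Briot and Bouquet.
\end{proof}

Let $N(\xi)=(a^2+\xi^{-2})^{1/2}-\xi^{-1}$ for $\xi>0$.
Then $N'>0$, $N'(0+)=a^2/2$, $N(\xs)=1$ and $N(\infty)=a$.
Moreover,
\begin{equation}\label{eq:nullcline}
\cF(\xi,W)=\frac{(W-N)(W+N+2/\xi)}{W^2-1},\qquad\frac{2N}{\xi}-\frac2{\xs}=1-N^2.
\end{equation}

\begin{lem}\label{lem:real}
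There are two real slow solutions, depending continuously on $k$, with the following properties.
\begin{enumerate}[(i)]
\item The solution $\Win$ on $(0,\xs)$ extends to an odd analytic function near $0$, and $\xi/\xs<\Win<N$.
\item The solution $P$ on $(\xs,\infty)$ satisfies $N<P<\xi/\xs$, and it is the only solution tending to $a$ as $\xi\to+\infty$. For large $M$, it extends holomorphically to $D_M=\{\max(\re\xi,\im\xi)>M\}$, with $|P-a|\le C/M$ on $D_M$ and
\begin{equation}\label{eq:P asymptotics}
P(\xi)=a-\xi^{-1}+O(|\xi|^{-2})\qquad\text{as }\xi\to+i\infty.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(i) The substitution $W=\xi Y(x)$, $x=\xi^2$, leads to
\[
2xY'=\frac{xY^2+2Y-a^2}{xY^2-1}-Y.
\]
At $x=0$, the right-hand side is $a^2-3Y$.
Hence there is an analytic solution with $Y(0)=a^2/3$.
As $1/\xs<a^2/3<a^2/2$, the corresponding $\Win$ starts between $\xi/\xs$ and $N$.
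On the first curve $\cF=1>1/\xs$, and on the second $\cF=0<N'$.
So $\Win$ stays between the curves up to $\xs$.
This means $N'(\xs)+o(1)\le Z\le1/\xs<Z_+$, and $\Win$ is slow by Lemma~\ref{lem:sonic}(i).

(ii) Write $\cF(\xi,a+Y)=a\xs Y+\cN(\xi,Y)$.
For small $Y$ and large $\xi$, we have $|\cN|\le C(|Y|^2+|\xi|^{-1})$ and $|\del_Y\cN|\le C(|Y|+|\xi|^{-1})$.
The equation
\[
Y(\xi)=-\int_0^\infty\e^{-a\xs s}\cN(\xi+s,Y(\xi+s))\srd s
\]
is thus solved by contraction among holomorphic functions on $D_M$ bounded by $C/M$.
The function $P=a+Y$ solves \eqref{eq:ode}, is real on the real axis and is continuous in $k$.
Since $M$ can be any large number, Cauchy's estimate gives $P'=O(|\xi|^{-2})$ on the imaginary axis.
Inserting this into \eqref{eq:ode}, we obtain \eqref{eq:P asymptotics}.
Uniqueness follows from $\del_W\cF\ge a\xs/2$ for real $(\xi,W)$ near $(\infty,a)$.

If $P\le N$ at some large real $\xi$, then $P$ decreases from there on by \eqref{eq:nullcline}, which contradicts $P\to a$.
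Hence $N<P<\xi/\xs$ for large $\xi$.
The barriers used in (i) preserve these inequalities as $\xi$ decreases to $\xs$, and $P$ is slow for the same reason as $\Win$.
\end{proof}

\subsection{The separatrix as a Pick function}

We recall a classical representation, see \cite[Ch.~II]{Don:74}.
If $f$ is holomorphic with $\im f>0$ on the upper half-plane and $\xi f(\xi)\to-1$ as $\xi\to+i\infty$, then $f(\xi)=\int(x-\xi)^{-1}\srd\mathfrak m(x)$ for a probability measure $\mathfrak m$ on $\R$.
This measure vanishes on open intervals to which $f$ extends continuously with real values.

\begin{prop}\label{prop:pick}
The solution $P$ extends holomorphically to the upper half-plane, where $\im P>0$.
Its boundary values on a small interval to the left of $\xs$ are not real.
\end{prop}

\begin{proof}
\emph{Step 1: Positivity near infinity.}
For real $W\ne\pm1$, we have
\begin{equation}\label{eq:imF}
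\im\cF(\xi,W)=-\frac{2W}{W^2-1}\,\frac{\im\xi}{|\xi|^2}.
\end{equation}
Consider a solution on a horizontal line with $\im\xi>0$, in a region where $|\xi|$ is large and $W$ is close to $a$.
There, $\im W'=\im\cF(\xi,\re W)+\Lambda\im W$ with a real function $\Lambda\ge a\xs/2$, and the first term is negative by \eqref{eq:imF}.
We conclude the following.
\begin{itemize}
\item[$(*)$] If $\im W\le0$ at some point, then to the right of this point $\im W$ is negative and $|\im W|$ grows exponentially, as long as $(\xi,W)$ stays in this region.
\end{itemize}
In particular, $\im P>0$ on $\HH_M$, where $\HH_\eta=\{\im\xi>\eta\}$.

Let $\eta\ge0$ be minimal such that $P$ extends to $\HH_\eta$ with $\im P>0$.
Both $P-a$ and $a-a^2/P$ have positive imaginary part, and both equal $-\xi^{-1}+O(|\xi|^{-2})$ as $\xi\to+i\infty$ by \eqref{eq:P asymptotics}.
Hence there are probability measures $\mathfrak m_1$, $\mathfrak m_2$ with
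\begin{equation}\label{eq:herglotz}
P(\xi)=a-\int\frac{\rd\mathfrak m_1(x)}{\xi-i\eta-x},\qquad\frac{a^2}{P(\xi)}=a+\int\frac{\rd\mathfrak m_2(x)}{\xi-i\eta-x}.
\end{equation}

\emph{Step 2: No zeros on the boundary.}
Suppose that $P$ extends holomorphically to a point $\xi_0\in\del\HH_\eta\setminus\{0\}$ with $P(\xi_0)=0$.
Then $P'(\xi_0)=\cF(\xi_0,0)=a^2$, so $a^2/P$ has residue $1$ at $\xi_0$.
Thus $\mathfrak m_2$ has an atom of mass one, and it is a Dirac measure.
This gives $a^2/P=a+(\xi-\xi_0)^{-1}$, so $P$ is a rational function with a simple pole.
At this pole, $(P^2-1)P'$ has a pole of order four, while $P^2+2P/\xi-a^2$ has one of order at most two.
This contradicts \eqref{eq:ode}.

\emph{Step 3: We have $\eta=0$.}
Assume that $\eta>0$, and let $\im\xi_0=\eta$.
If $P$ has a finite cluster value different from $\pm1$ at $\xi_0$, then it extends across $\xi_0$ by the local existence theorem for \eqref{eq:ode}.
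Otherwise, as the cluster set is connected, $P$ tends to $\infty$, $1$ or $-1$.
The first case is impossible, since then $P'\to1$.
If $P\to\pm1$, then \eqref{eq:ode} gives $((P\mp1)^2)'\to2(1/\xi_0\mp1/\xs)\eqqcolon\Gamma$, and so
\[
(P\mp1)^2=(\Gamma+o(1))(\xi-\xi_0),\qquad\arg\Gamma\in(-\pi,0).
\]
On a small upper semicircle around $\xi_0$, the right-hand side takes a positive real value.
At this point $P$ is real, which is a contradiction.
Therefore $P$ extends across $\xi_0$, with $P(\xi_0)\ne\pm1$.

If $P(\xi_0)$ were real, then $\im P$ would attain its minimum over $\del\HH_\eta$ at $\xi_0$, and hence $\im P'(\xi_0)=0$.
By \eqref{eq:imF}, this would force $P(\xi_0)=0$, which is excluded by Step 2.
So $\im P>0$ on all of $\del\HH_\eta$.

By \eqref{eq:herglotz} and dominated convergence, $P(x+i\eta+i)\to a$ as $x\to\pm\infty$.
The constant $a$ solves the limit equation $W'=\cF(\infty,W)$.
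By continuous dependence, there is $x_1$ such that for $|x|\ge x_1$, the solution $P$ extends to the disc of radius $2$ around $x+i\eta+i$ and stays in the region considered in Step 1.
Together with the compactness of $[-x_1,x_1]$, this extends $P$ to $\HH_{\eta'}$ for some $\eta'\in(0,\eta)$, with $\im P>0$ for $|\re\xi|\le x_1$.
Suppose that $\im P\le0$ at a point with $\eta'<\im\xi<\eta$.
If $\re\xi>x_1$, then $(*)$ contradicts the boundedness of $P$.
If $\re\xi<-x_1$, then $(*)$ contradicts $\im P>0$ at $\re\xi=-x_1$.
Hence $\im P>0$ on $\HH_{\eta'}$, contrary to the choice of $\eta$.

\emph{Step 4: The boundary values.}
By the identity theorem, the extension agrees with the real solution on $(\xs,\infty)$ and with the continuation from Lemma~\ref{lem:sonic}(ii).
Suppose that it is real at one point immediately to the left of $\xs$.
By uniqueness, it is then real at all such points, and $0<P<1$ there because $P$ is slow.
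Let $(\xi_1,\xs)\subset(0,\xs)$ be the maximal interval to which $P$ extends as a solution with values in $(0,1)$.
On this interval $P'>0$, since $\im P>0$ above it.
If $\xi_1>0$, then maximality gives $P(\xi_1)=0$, which is excluded by Step 2.
Thus $\xi_1=0$.

From $P'>0$, $0<P<1$ and \eqref{eq:ode}, we get $a^2/P>2/\xi$ on $(0,\xs)$.
On the other hand, $a^2/P$ is now continuous and real on $(0,\infty)$, so $\mathfrak m_2$ is supported in $(-\infty,0]$.
Then \eqref{eq:herglotz} yields $a^2/P\le a+1/\xi$.
These two inequalities are incompatible for small $\xi$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:profiles}}

By Lemma~\ref{lem:sonic}(iii), there is a continuous complex function $C(k)$ with
\[
P-\Win=C(k)|\zeta|^k(1+O(\zeta))\qquad\text{as }\zeta\uparrow0.
\]
On this ray, $P$ and $\overline P$ are distinct slow solutions, and $\im P\ge0$, by Proposition~\ref{prop:pick}.
Applying Lemma~\ref{lem:sonic}(iii) to them, we find that
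\begin{equation}\label{eq:imC}
\im C(k)>0\qquad\text{for all }k\ge7.
\end{equation}
Consequently, $\im(\e^{-i\pi k}C(k))$ has opposite signs at $k=n$ and $k=n+1$.
We fix a zero $k\in(n,n+1)$ of this function.

There are real numbers $C_P$ and $C_{\mathrm{in}}$ such that $P-\Wan=C_P\zeta^k(1+O(\zeta))$ in the half-disc and $\Win-\Wan=C_{\mathrm{in}}|\zeta|^k(1+O(\zeta))$ for $\zeta<0$.
Hence $C(k)=C_P\e^{i\pi k}-C_{\mathrm{in}}$.
The choice of $k$ gives $C_{\mathrm{in}}\sin\pi k=0$, so that $\Win=\Wan$.
Thus $\Win$ continues analytically through the sonic point, and we call the resulting solution $W$.
Since $n$ is odd, $\sin\pi k<0$, and \eqref{eq:imC} gives $C_P<0$.
Therefore $W>P>N>1$ to the right of $\xs$.

It follows that $W$ exists on $[0,\infty)$, because $\cF$ is bounded for $\xi\ge\xs$ and $W>1$ away from $1$.
By \eqref{eq:nullcline}, $W'(0)=a^2/3$ and $W'(\xs)=Z_-$, we have $W'>0$ everywhere.
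A finite limit of $W$ at infinity would have to be $a$, which is excluded by the uniqueness of $P$.
Hence $W\to\infty$ and $W'\to1$, and then \eqref{eq:ode} shows that $V=W-\xi$ satisfies $V'=O(\xi^{-2})$.
So $V$ has a finite limit.
As a function of $x=1/\xi$, it solves the regular equation
\[
\frac{\rd V}{\rd x}=-\frac{\beta+2xV}{(1+xV)^2-x^2}.
\]
Define $\Sigma$ by $\Sigma(0)=0$ and $\Sigma'=-WV'$.
Then $V$ and $\Sigma+\beta\log\xi$ are analytic functions of $1/\xi$ at infinity.
Near the origin, $V$ is odd and $\Sigma$ is even, so the associated radial fields are analytic on $\R^3$.
This gives the last two bounds in \eqref{eq:profile bounds}.
The first one holds because the eigenvalues $W'$ and $W/\xi$ of the symmetric matrix $\Id+\nabla U$ are positive and tend to $1$.\qed

\section{Linear Theory}\label{sec:linear}

From now on, we fix a profile from Theorem~\ref{thm:profiles} and set
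\begin{equation}\label{eq:alpha}
\alpha=\tfrac16\min\{\beta-1,2-\beta\}.
\end{equation}
For a length $\ell\in(0,1]$, let $\bar u=U(x/\ell)$ and $\bar\sigma=\Sigma(x/\ell)-\beta\log\ell+\mathrm{const}$.
This pair solves the isothermal Euler equations with time variable $-\ell$.
The linearized equations for $w=(\phi,\psi)\in\R\times\R^3$ are
\begin{equation}\label{eq:linear}
-\del_\ell w+\cM w=f,\qquad\cM w\coloneqq\bar u\cdot\nabla w+(\mdiv\psi,\nabla\phi)+\psi\cdot\nabla(\bar\sigma,\bar u).
\end{equation}

Let $M_0=1+\sup|U|+\sup|\xi||\nabla U|$ and $A=(2M_0+1)/\theta$.
We define
\[
d=A\ell+|x|,\qquad\|f\|_{j,\gamma}^2=\sum_{i=0}^j\int_{\R^3}d^{2i-3-2\gamma}|\nabla^if|^2\srd x.
\]
Put $\varrho(x)=d(x)/20$.
Since $d$ is $1$-Lipschitz, the support of $f$ can be covered with bounded overlap by balls $B_{\varrho(x_i)}(x_i)$ centered in it.
Uniformly in $\ell$, we then have
\begin{equation}\label{eq:cover}
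\|f\|_{j,\gamma}^2\simeq\sum_i\varrho(x_i)^{-2\gamma}\|f(x_i+\varrho(x_i)\,\cdot)\|_{\rH^j(B_1)}^2.
\end{equation}
Inequalities on the unit ball thus carry over to these norms.
We use this for the Sobolev embedding, for interpolation of intermediate derivatives, and for the product estimate
\begin{equation}\label{eq:product}
\|\nabla^if_1\,\nabla^{i'}f_2\|_{\rL^2(B_1)}\le C\|f_1\|_{\rH^j(B_1)}\|f_2\|_{\rH^j(B_1)},\qquad i+i'\le j,\quad j\ge2.
\end{equation}

The first estimate controls $w$ everywhere in terms of its $\rL^2$-norm in a core of size $\ell$.

\begin{prop}\label{prop:energy}
There is $R\ge A$ such that the following holds for every sufficiently large integer $m$ and $\omega=d^{m-3/2-\alpha}$.
There is a quadratic functional $E\simeq\|w\|_{m,\alpha}^2$ such that compactly supported solutions of \eqref{eq:linear} which are smooth in $x$ satisfy
\[
-\del_\ell E\le C\ell^{-1-2\alpha}\|w(\ell\,\cdot)\|_{\rL^2(B_R)}^2+2\int\omega^2\nabla^mf\cdot\nabla^mw\srd x+C\|f\|_{0,\alpha}\|w\|_{0,\alpha}.
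\]
\end{prop}

\begin{proof}
In this proof, $C_*$ denotes constants that are independent of $m$ and $R$.
We apply the full tensor $\nabla^m$ to \eqref{eq:linear} and test with $\omega^2\nabla^mw$.
The terms in which a derivative in $\ell$ or $x$ falls on the weight contribute at most $(m-\frac32-\alpha)(M_0-A)\int\omega^2d^{-1}|\nabla^mw|^2$.
The leading part of $[\nabla^m,\bar u\cdot\nabla]$ consists of $m$ terms, in each of which $\nabla\bar u$ acts on one index of $\nabla^mw$.
By \eqref{eq:profile bounds}, with $\xi=x/\ell$,
\[
-d\,\nabla\bar u\le(A+|\xi|)\min\{1-\theta,M_0/|\xi|\}\Id\le\bigl((1-\theta)A+M_0\bigr)\Id.
\]
The total coefficient of $m$ is therefore $2M_0-\theta A=-1$.
For the other terms, we use $|\nabla^j(\bar\sigma,\bar u)|\le C_jd^{-j}$.
With $E_m=\int\omega^2|\nabla^mw|^2$, we arrive at
\[
-\tfrac12\del_\ell E_m\le(C_*-m)\int\omega^2d^{-1}|\nabla^mw|^2+C\|w\|_{m-1,\alpha+\frac12}\|w\|_{m,\alpha+\frac12}+\int\omega^2\nabla^mf\cdot\nabla^mw.
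\]
The first integral is the top-order part of $\|w\|^2_{m,\alpha+1/2}$.
For $m\ge C_*+1$, interpolation thus bounds the first two terms by $C\|w\|_{0,\alpha+1/2}^2$.

Next, let $\omega_0^2=(R\ell+|x|)d^{-4-2\alpha}$ and $E_0=\int\omega_0^2|w|^2$.
Testing \eqref{eq:linear} with $\omega_0^2w$ gives
\[
-\del_\ell E_0\le\int\Bigl(\frac{C_*}{d}-\frac{R}{R\ell+|x|}\Bigr)\omega_0^2|w|^2+C\|f\|_{0,\alpha}\|w\|_{0,\alpha}.
\]
If $R\ge2C_*+2$, the bracket is at most $-1/d$ for $|x|\ge R\ell$.
As $\omega_0^2\ge d^{-3-2\alpha}$, the integral is at most $-\|w\|_{0,\alpha+1/2}^2+C\ell^{-1-2\alpha}\|w(\ell\,\cdot)\|_{\rL^2(B_R)}^2$.
The claim follows with $E=E_m+\Lambda E_0$ and $\Lambda$ large.
\end{proof}

To study the core, we pass to $s=-\log\ell$ and $\hat w(s,\xi)=w(\ell,\ell\xi)$ for $\xi\in B_R$.
Then \eqref{eq:linear} reads
\begin{equation}\label{eq:similarity}
\del_s\hat w=\cL\hat w+\ell f(\ell\,\cdot),\qquad\cL\hat w\coloneqq-(\xi+U)\cdot\nabla\hat w-(\mdiv\hat\psi,\nabla\hat\phi)-\hat\psi\cdot\nabla(\Sigma,U).
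\end{equation}

\begin{prop}\label{prop:semigroup}
Let $m$ be sufficiently large and $\cH=\rH^{m-2}(B_R)^4$.
Then $\cL$, without boundary conditions, generates a $\rC_0$-semigroup on $\cH$.
There are $\delta\in(\alpha,2\alpha)$, a projection $\cP$ onto a finite-dimensional space $\mathrm Y\ne\{0\}$ commuting with the semigroup, and an inner product on $\mathrm Y$ with norm $|\cdot|$, such that for some $C,c'>0$,
\[
\|\e^{s\cL}(\Id-\cP)\|\le C\e^{-\delta s}\quad(s\ge0),\qquad\langle(\cL+\delta)y,y\rangle\ge c'|y|^2\quad(y\in\mathrm Y).
\]
Moreover, there is a linear map $\iota\colon\mathrm Y\to\rC_c^\infty(B_{2R})^4$ with $\cP(\iota y|_{B_R})=y$.
\end{prop}

\begin{proof}
Extend an element of $\cH$ to $\rH^{m-2}(\R^3)$, solve the symmetric hyperbolic system \eqref{eq:linear} with $f=0$ starting from $\ell=1$, and form $\hat w(s)$.
Since $R>1+\sup|U|$, the boundary terms in the energy estimates for \eqref{eq:similarity} on $B_R$ are non-positive.
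Hence $\hat w(s)$ does not depend on the extension.
This defines a $\rC_0$-semigroup whose generator agrees with $\cL$ on smooth functions.
By \eqref{eq:profile bounds}, the energy estimates give $\|\hat w(s)\|_{\rL^2}\le\e^{C_*s}\|\hat w(0)\|_{\rL^2}$ and
\[
\tfrac12\del_s\|\nabla^j\hat w\|_{\rL^2}^2\le(C_*-j\theta)\|\nabla^j\hat w\|_{\rL^2}^2+C_j\|\hat w\|_{\rH^{j-1}}\|\nabla^j\hat w\|_{\rL^2},
\]
with $C_*$ independent of $j$.
For $j=m-2\ge(C_*+2)/\theta$, interpolation yields
\[
\|\e^{s\cL}\hat w_0\|_\cH\le C\e^{-s}\|\hat w_0\|_\cH+C(s)\|\hat w_0\|_{\rL^2}.
\]
Since $\cH\hookrightarrow\rL^2$ is compact, the last term is an arbitrarily small multiple of $\|\hat w_0\|_\cH$ on a suitable closed subspace of finite codimension.
So the essential norm of $\e^{s\cL}$ is at most $C\e^{-s}$, and the essential growth bound is at most $-1$.

By \cite[Cor.~IV.2.11 and Thm.~V.3.1]{EN:00}, the spectrum of $\cL$ in $\{\re z\ge-1/2\}$ consists of finitely many eigenvalues of finite algebraic multiplicity, and the growth bound on the complementary spectral subspace is less than $-1/2$.
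Choose $\delta\in(\alpha,2\alpha)$ such that no eigenvalue has real part $-\delta$, and let $\cP$ be the spectral projection for $\{\re z>-\delta\}$.
It is a real operator, and its range contains the stationary solution $(1,0)$.
The inner product exists by Lyapunov's theorem, since the spectrum of $\cL+\delta$ on $\mathrm Y$ lies in the open right half-plane.
Finally, the restrictions of $\rC_c^\infty(B_{2R})^4$ are dense in $\cH$, so $\cP$ maps them onto $\mathrm Y$.
\end{proof}

We fix $m\ge6$ such that both propositions apply.

\section{Finite-Time Blow-up for Large Data}\label{sec:blowup}

\subsection{Initial data and bootstrap assumptions}

We place the origin at $x_*$.
Given $\eps$, choose $r>0$ such that $8r<\min\{\eps,1/2,\dist(0,\del\Omega)\}$ and $|h_0-h_0(0)|\le\eps_0/2$ on $B_{8r}$.
We only consider $\ell\le r/A$, and we fix the constant in $\bar\sigma$ by
\[
\bar\sigma=\Sigma(x/\ell)+\beta\log(r/\ell)+\sigma_1.
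\]
By \eqref{eq:profile bounds} and \eqref{eq:cover}, there is $C'$, independent of $r$ and $\ell$, such that $\bar\sigma\ge\sigma_1-C'$ and $|w|\le C'\|w\|_{m,\alpha}$ on $B_{8r}$.
We set $\sigma_1=\sigma_*+2C'+2$.

Let $\chi_0\in\rC_c^\infty(B_{8r};[0,1])$ be equal to $1$ on $B_{7r}$, with $|\nabla\chi_0|\le2/r$, and put $c_0=\Theta(h_0(0))^{1/2}$.
For small $\ell_0>0$ and $y_0\in\mathrm Y$ with $|y_0|\le1$, we define
\begin{equation}\label{eq:data}
\Bigl(\sigma_0,\frac{u_0}{c_0}\Bigr)=(1-\chi_0)\Bigl(\log\rho^\circ,\frac{u^\circ}{c_0}\Bigr)+\chi_0\,(\bar\sigma,\bar u)\big|_{\ell=\ell_0}+\ell_0^\delta\,(\iota y_0)\Bigl(\frac x{\ell_0}\Bigr).
\end{equation}
We take $\ell_0$ so small that the last term is supported in $B_{r/4}$.
By \eqref{eq:profile bounds}, these data satisfy \eqref{eq:data bounds} with $C_0$ independent of $\eps$, $r$ and $\ell_0$.
They are bounded in every $\rC^j(\overline\Omega\setminus B_{r/4})$, uniformly in $\ell_0$.

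Let $(\sigma,u,h)$ be the maximal strong solution with data $(\sigma_0,u_0,h_0)$.
The final sound speed is not known in advance, so we track it.
With $c_h(t)=\Theta(h(t,0))^{1/2}$, we define $\ell(t)$ and $c(t)$ by
\begin{equation}\label{eq:modulation}
\dot\ell=-c,\qquad\dot c=\frac c\ell\,(c_h-c),\qquad\ell(0)=\ell_0,\quad c(0)=c_0,
\end{equation}
as long as $\ell>0$.
In terms of $s=-\log\ell$ and $s_0=-\log\ell_0$, this means $\del_sc=c_h-c$, that is,
\begin{equation}\label{eq:average}
c(s)=\e^{-(s-s_0)}c_h(s_0)+\int_{s_0}^s\e^{-(s-s')}c_h(s')\srd s'.
\end{equation}
We use $t$, $\ell$ and $s$ interchangeably as time variables, with $\del_t=-c\,\del_\ell$.
Fix $\chi\in\rC_c^\infty(B_{4r})$ equal to $1$ on $B_{3r}$, and set
\[
\hat u=u/c,\qquad w=(\phi,\psi)=\chi\,(\sigma-\bar\sigma,\hat u-\bar u),\qquad y=\ell^{-\delta}\cP\hat w.
\]
Initially, $y(0)=y_0$ and $\|w(0)\|_{m,\alpha}\le C\ell_0^{\delta-\alpha}$.

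We call $t_1\in[0,t_{\max})$ \emph{admissible} if $\ell>0$ on $[0,t_1]$ and, for all $t\le t_1$,
\begin{align}
\|w(t)\|_{m,\alpha}&\le1,\tag{B1}\label{B1}\\
\|h-h_0\|_{\rC^{\beta/4,\beta/2}([0,t]\times\overline\Omega)}&\le1,\tag{B2}\label{B2}\\
\|\sigma(t)-\sigma_0\|_{\rH^{1,8}(\Omega\setminus B_{2r})}+\|u(t)-u_0\|_{\rW^{1,\infty}(\Omega\setminus B_{2r})}&\le1,\tag{B3}\label{B3}\\
|y(t)|&\le1.\tag{B4}\label{B4}
\end{align}
The H\"older exponents in \eqref{B2} are $\beta/4$ in time and $\beta/2$ in space.

\subsection{Nonlinear estimates}

In this subsection, $t_1$ is admissible and $\ell_0$ is sufficiently small.
Constants may depend on $r$, but not on $\ell_0$, $y_0$ or $t_1$.
The symbol $o(1)$ refers to $\ell_0\to0$ and is uniform in $y_0$ and $t_1$.
We begin with the sound speed, the thermodynamic variables and the region away from the origin.

\begin{lem}\label{lem:outer}
The following assertions hold on $[0,t_1]$.
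\begin{enumerate}[(i)]
\item We have $t_1\le2\ell_0/c_0$, $c=c_0+o(1)$ and $|c-c_h|+\ell|\dot c|\le C\ell^{\beta/4}$.
\item The left-hand sides of \eqref{B2} and \eqref{B3} are $o(1)$, and $(u,h)$ is bounded in $\E_8\cap\rL^\infty(\rW^{1,\infty})$ on $\Omega\setminus B_{2r}$.
\item On $B_{7r}$, we have $\sigma\ge\sigma_*+1$ and $|h-h_0(0)|\le\frac34\eps_0$. The solution is smooth in $x$ on $B_{6r}$, and $|\nabla^j(\sigma,u,h)|\le C_j$ on $B_{6r}\setminus B_{5r/2}$ for all $j$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) For $t\le\min\{t_1,2\ell_0/c_0\}$, we have $h=h_0+o(1)$ by \eqref{B2}, and hence $c=c_0+o(1)$ by \eqref{eq:average}.
Since $\ell$ stays positive, this forces $t_1\le2\ell_0/c_0$.
For $s'\le s$, the corresponding times differ by at most $C\e^{-s'}$, so \eqref{B2} gives $|c_h(s)-c_h(s')|\le C\e^{-\beta s'/4}$.
Inserting this into \eqref{eq:average} and using \eqref{eq:modulation} yields the claim.

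(ii) By \eqref{B1}, we have $|\nabla(\sigma,u)|\le C/d$ on $B_{3r}$.
Together with \eqref{B3}, this shows that $u$ is bounded and that $\nabla(\sigma,u)$ is bounded in $\rL^\infty(0,t_1;\rL^q(\Omega))$ for every $q<3$.
Thus $h_i-h_{0,i}$ solves an equation with the left-hand side of \eqref{eq:system}$_3$, zero initial value, and a right-hand side bounded in $\rL^\infty(0,t_1;\rL^q)$.
Its leading coefficient is uniformly H\"older continuous by \eqref{B2}.
As $\beta<2$, we can choose $q<3$ and $p<\infty$ with $2-2/p-3/q>\beta/2$.
Then \eqref{eq:maxreg} and the parabolic Sobolev embedding bound the left-hand side of \eqref{B2} by $Ct_1^{1/p}=o(1)$.

On $\Omega\setminus B_{r/2}$, the function $\sigma$ is bounded in $\rL^\infty(\rH^{1,8})$, its time derivative in $\rL^\infty(\rL^8)$, and $u$ in $\rL^\infty(\rW^{1,\infty})$.
The local version of \eqref{eq:maxreg} then bounds $h$ in $\E_8\cap\rL^\infty(\rW^{1,\infty})$ on $\Omega\setminus B_r$.
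Let $\chi_1$ be a smooth function vanishing on $B_r$ and equal to $1$ outside $B_{3r/2}$.
On its support, $\e^{-\sigma}/\Qm$ is bounded below and uniformly H\"older continuous, and
\[
\bigl(\del_t-\e^{-\sigma}\Qm^{-1}\rL\bigr)\bigl(\chi_1(u-u_0)\bigr)\quad\text{is bounded in }\rL^\infty(0,t_1;\rL^8).
\]
After modifying the coefficient inside $B_r$, we deduce from \eqref{eq:maxreg} that $\|\chi_1(u-u_0)\|_{\E_8}\le Ct_1^{1/8}$.

Finally, let $\chi_2$ vanish on $B_{3r/2}$ and be equal to $1$ outside $B_{2r}$.
Then
\[
\rD_t\bigl(\chi_2(\sigma-\sigma_0)\bigr)=-\chi_2(\mdiv u+u\cdot\nabla\sigma_0)+(\sigma-\sigma_0)\,u\cdot\nabla\chi_2,
\]
and the right-hand side is bounded in $\rL^8(0,t_1;\rH^{1,8})$.
The velocity vanishes on $\del\Omega$, and its gradient is bounded on the support of $\chi_2$.
The transport estimate in $\rH^{1,8}$ therefore gives $\|\chi_2(\sigma-\sigma_0)\|_{\rH^{1,8}}\le Ct_1^{7/8}$.
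This proves (ii).

(iii) The bound for $\sigma$ follows from the choice of $\sigma_1$, using \eqref{B1} on $B_{3r}$ and (ii) elsewhere.
The bound for $h$ follows from (ii) and the choice of $r$.
Lemma~\ref{lem:interior} with $O=B_{7r}$ now gives smoothness, and with $O=B_{7r}\setminus\overline{B_{2r}}$ it gives the uniform bounds.
\end{proof}

We write $f=O_j(d^\gamma)$ if $\|f(t,x+\varrho\,\cdot)\|_{\rH^j(B_1)}\le C\varrho^\gamma$ for all $t\le t_1$ and $x\in B_{4r}$, where $\varrho=d(t,x)/20$.
For $f$ supported in $B_{4r}$ and $\gamma'<\gamma$, the inequality $d\ge\ell$ and \eqref{eq:cover} imply
\begin{equation}\label{eq:shift}
\|f\|_{j,\gamma}\le\ell^{\gamma'-\gamma}\|f\|_{j,\gamma'},\qquad\text{and}\qquad\|f\|_{j,\gamma}\le C\ell^{\gamma'-\gamma}\ \text{ if }f=O_j(d^{\gamma'}).
\end{equation}
By \eqref{eq:profile bounds}, \eqref{B1} and Lemma~\ref{lem:outer}(iii), we have
\begin{equation}\label{eq:fluid bounds}
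\hat u=O_m(1),\qquad\nabla\sigma=O_{m-1}(d^{-1}),\qquad\e^{-\sigma}\simeq d^\beta.
\end{equation}
These bounds also hold on the balls of radius $2\varrho$.
The next lemma expresses that the flow becomes isothermal at the origin.

\begin{lem}\label{lem:h}
We have $h-h(t,0)=O_m(d^{\beta/2})$.
\end{lem}

\begin{proof}
Fix $t_0\le t_1$ and $x_0\in B_{4r}$, let $\varrho=d(t_0,x_0)/20$, and put
\[
H(t,x)=h(t_0+\varrho^2t,x_0+\varrho x)-h(t_0,0),\qquad-\min\{4,t_0/\varrho^2\}<t\le0,\quad|x|<2.
\]
We have $d\simeq\varrho$ on this cylinder, and $|H|\le C\varrho^{\beta/2}$ by \eqref{B2}.
If the cylinder reaches the initial time, all spatial derivatives of $H$ are $O(\varrho)$ there.
In the rescaled variables,
\begin{equation}\label{eq:H}
\del_tH_i-\kappa_i(h)\Delta H_i=-\varrho(u-b_i\e_3)\cdot\nabla H_i+\varrho\,G_i\cdot\nabla(\sigma,u)+\varrho^2S_i.
\end{equation}
By \eqref{eq:fluid bounds}, the functions $u$ and $\nabla(\sigma,u)$ are bounded in $\rL^\infty(\rH^{m-1}(B_2))$.
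The local version of \eqref{eq:maxreg} gives $|\nabla H|\le C\varrho^{\beta/2}$ on a smaller cylinder.

Now let $1\le j\le m$.
Since $\nabla H$ is bounded and the $S_i$ have bounded derivatives on $\cK$, the Moser inequalities give
\[
\|(\del_t-\kappa_i(h)\Delta)\nabla^{j-1}H_i\|_{\rL^2}\le C\bigl(\varrho+\|H\|_{\rH^j}\bigr)
\]
on balls inside this cylinder.
We test with $-\mdiv(\eta^2\nabla\nabla^{j-1}H_i)$, where $\eta$ is a space-time cut-off function.
For nested cylinders $Q'\subset Q$, this yields
\[
\|\nabla^jH\|_{\rL^\infty\rL^2(Q')}+\|\nabla^{j+1}H\|_{\rL^2(Q')}\le C\bigl(\varrho+\|H\|_{\rL^2\rH^j(Q)}\bigr).
\]
By induction on $j$, we obtain $\|H(0)\|_{\rH^m(B_1)}\le C\varrho^{\beta/2}$.
\end{proof}

\begin{prop}\label{prop:nonlinear}
The function $w$ solves \eqref{eq:linear} with a right-hand side $f$ satisfying
\[
\|f\|_{m-2,\alpha}\le C\ell^{\alpha-1}\qquad\text{and}\qquad\int\omega^2\nabla^mf\cdot\nabla^mw\srd x\le C\ell^{\alpha-1}.
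\]
\end{prop}

\begin{proof}
Let $\nu=\e^{-\sigma}/(c\,\Qm)$.
We divide the first two equations of \eqref{eq:system} by $c$ and $c^2$, respectively, subtract the equations for $(\bar\sigma,\bar u)$, and multiply by $\chi$.
This gives
\[
f=-\psi\cdot\nabla w+(0,\nu\rL\psi+f_1+f_2)+f_3,
\]
where
\[
f_1=\chi\Bigl(\nu\rL\bar u-\frac{g\e_3+\dot c\,\hat u}{c^2}\Bigr),\qquad
f_2=\chi\Bigl(\Bigl(1-\frac{\Theta(h)}{c^2}\Bigr)\nabla\sigma+\frac bc\,\del_z\hat u-\frac{\nabla\Pi(h)}{c^2\Qm}\Bigr).
\]
The cut-off error $f_3$ is supported in $\{3r\le|x|\le4r\}$ and contains no time derivatives.
Hence $\|f_3\|_{m,\alpha}\le C$ by Lemma~\ref{lem:outer}(iii).

By \eqref{eq:fluid bounds} and Lemma~\ref{lem:h}, we have $\nu\simeq d^\beta$ and $\nu=O_m(d^\beta)$.
Lemma~\ref{lem:outer}(i) and Lemma~\ref{lem:h} give $1-\Theta(h)/c^2=O_m(d^{\beta/4})$.
Moreover, $b=O_m(d)$.
Indeed, in the first case of Assumption~\ref{asu}(ii), we have $q_\rc<\qac$ by \eqref{B2} and thus $q_\rr\equiv0$ by Proposition~\ref{prop:local}, while in the second case $V_\rr=O_m(d)$.
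It follows that $f_2=O_{m-1}(d^{\beta/4-1})$.
Using \eqref{eq:product}, \eqref{eq:shift} and \eqref{B1}, we find
\begin{align*}
\|f_1\|_{m,\alpha}&\le C\ell^{\beta-2-\alpha}+C\ell^{\beta/4-1-\alpha}, &\|f_2\|_{m-1,\alpha}&\le C\ell^{\beta/4-1-\alpha},\\
\|\psi\cdot\nabla w\|_{m-1,\alpha}&\le C\ell^{\alpha-1}, &\|\nu\rL\psi\|_{m-2,\alpha}&\le C\ell^{\beta-2}.
\end{align*}
Since $2\alpha\le\min\{\beta-1,\beta/4\}$ by \eqref{eq:alpha}, all these terms are at most $C\ell^{\alpha-1}$.
This proves the first estimate, and it settles the contributions of $f_1$ and $f_3$ to the second one.

For $\psi\cdot\nabla w$, we integrate the term $\psi\cdot\nabla\nabla^mw$ by parts.
The commutator consists of products of derivatives of $\nabla\psi$ and $\nabla w$ of total order $m-1$, so \eqref{eq:product} applies to it.
As $\psi=O_m(d^\alpha)$, the total contribution is at most $C\ell^{\alpha-1}\|w\|_{m,\alpha}^2$.

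It remains to treat $\nu\rL\psi$ and $f_2$.
We only control $m-1$ derivatives of $f_2$, and the missing one will be supplied by the viscosity.
Put $\gamma=\alpha+1-\beta/2$ and
\[
\cD=\|\omega d^{\beta/2}\nabla^{m+1}\psi\|_{\rL^2},\qquad\cN=\|\psi\|_{m,\gamma}\le\ell^{\beta/2-1},
\]
so that $\|\psi\|_{m+1,\gamma}\le\cD+\cN$.
The weight $\varpi=\omega\nu^{1/2}$ satisfies $|\nabla\varpi|\le C\varpi/d$.
For $\Psi=\nabla^m\psi$, integration by parts gives
\[
\int\varpi^2\,\rL\Psi\cdot\Psi\le-\min\{\mu,2\mu+\lambda\}\|\nabla(\varpi\Psi)\|_{\rL^2}^2+C\bigl\||\nabla\varpi|\Psi\bigr\|_{\rL^2}^2\le-c''\cD^2+C\cN^2
\]
with $c''>0$.
The commutator $[\nabla^m,\nu]\rL\psi$ consists of products of derivatives of $\nabla\nu$ and $\nabla^2\psi$ of total order $m-1$.
By \eqref{eq:cover} and \eqref{eq:product}, it contributes at most $C(\cD+\cN)\cN$.
Finally, one integration by parts and \eqref{eq:shift} yield
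\[
\Bigl|\int\omega^2\nabla^mf_2\cdot\nabla^m\psi\Bigr|\le C\|f_2\|_{m-1,2\alpha-\gamma}\,\|\psi\|_{m+1,\gamma}\le C\ell^{-\beta/4-\alpha}(\cD+\cN).
\]
By Young's inequality, these three contributions add up to at most $C\ell^{\beta-2}+C\ell^{-\beta/2-2\alpha}$.
This is bounded by $C\ell^{\alpha-1}$, because $\alpha\le\beta-1$ and $3\alpha\le1-\beta/2$.
\end{proof}

\begin{prop}\label{prop:close}
On $[0,t_1]$, we have $\|w\|_{m,\alpha}=o(1)$.
Moreover, $\del_s|y|^2>0$ at every time in $[0,t_1]$ at which $|y|=1$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:nonlinear}, the forcing term in \eqref{eq:similarity} satisfies
\[
\|\ell f(\ell\,\cdot)\|_\cH\le C\ell^{1+\alpha}\|f\|_{m-2,\alpha}\le C\e^{-2\alpha s}.
\]
Hence $\del_sy=(\cL+\delta)y+O(\ell_0^{2\alpha-\delta})$, and the second assertion follows from Proposition~\ref{prop:semigroup} and $\delta<2\alpha$.
By Duhamel's formula,
\[
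\|(\Id-\cP)\hat w(s)\|_\cH\le C\e^{-\delta(s-s_0)}\ell_0^\delta+C\int_{s_0}^s\e^{-\delta(s-s')}\e^{-2\alpha s'}\srd s'\le C\ell^\delta.
\]
Together with \eqref{B4}, this gives $\|\hat w\|_\cH\le C\ell^\delta$.
Propositions~\ref{prop:energy} and~\ref{prop:nonlinear} then yield
\[
-\del_\ell E\le C\ell^{2(\delta-\alpha)-1}+C\ell^{\alpha-1}.
\]
Since $\delta>\alpha$, integration from $\ell$ to $\ell_0$ shows that $E\le C\ell_0^{2(\delta-\alpha)}+C\ell_0^\alpha$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\ell_0$ so small that the preceding results apply, that $2\ell_0/c_0<\eps$, and that the left-hand sides of \eqref{B1}--\eqref{B3} are at most $\eps/2$ at admissible times.
For $|y_0|\le1$, let $t_e(y_0)\le2\ell_0/c_0$ be the supremum of the admissible times.
We claim that $\ell(t)\to0$ as $t\uparrow t_e(y_0)$ for some $y_0$.

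Suppose, to the contrary, that $\ell$ stays away from zero up to $t_e(y_0)$ for each $y_0$.
By \eqref{B1}, Lemma~\ref{lem:outer}(ii) and Lemma~\ref{lem:h}, each solution is then bounded in $\mathrm X_\gamma$ up to $t_e$, with $h$ in a compact subset of $\cO$.
Hence $t_e<t_{\max}$ by Proposition~\ref{prop:local}.
In view of the margins in Lemma~\ref{lem:outer}(iii), Lemma~\ref{lem:interior} shows that the solution remains smooth in $x$ on $B_{6r}$ for a short time after $t_e$.
All quantities in \eqref{B1}--\eqref{B4} are therefore continuous at $t_e$, and $y$ is continuously differentiable there.
So $t_e$ is admissible, and since \eqref{B1}--\eqref{B3} hold strictly, $|y(t_e)|=1$.
By Proposition~\ref{prop:close}, we have $|y|<1$ before $t_e$ and $|y|>1$ immediately after $t_e$.
In particular, $t_e=0$ if $|y_0|=1$.

We show that $y_0\mapsto y(t_e)$ is continuous.
Let $y_0^j\to y_0$, and assume after passing to a subsequence that $t_e^j\to t'$.
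Consider times $t_j\le t_e^j$ converging to some $t$ which is at most slightly larger than $t_e$.
By Proposition~\ref{prop:local} and \eqref{eq:modulation}, the functions $\hat w^j(t_j)$ converge to $\hat w(t)$ in $\rL^2(B_R)$.
They are bounded in $\rH^m(B_R)$ by \eqref{B1}, so they converge in $\cH$, and $y^j(t_j)\to y(t)$.
If $t'>t_e$, this gives $|y(t)|\le1$ immediately after $t_e$, which is false.
Thus $t'\le t_e$ and $y^j(t_e^j)\to y(t')$.
Then $|y(t')|=1$, which forces $t'=t_e$.

We have obtained a continuous retraction of the closed unit ball of $\mathrm Y$ onto its boundary.
This contradicts Brouwer's theorem, and the claim follows.

Choose $y_0$ as in the claim, and put $t_*=t_e(y_0)$.
By \eqref{B1}, we have $\sigma(t,0)=-\beta\log\ell+O(1)\to\infty$ as $t\uparrow t_*$, so $t_{\max}=t_*<\eps$.
Assertion (i) follows from \eqref{B2}, its improved form and Proposition~\ref{prop:local}.
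By \eqref{B2} and Lemma~\ref{lem:outer}(i), we have $c=c_*+O(\ell^{\beta/4})$, and hence
\[
\ell(t)=\int_t^{t_*}c(t')\srd t'=c_*(t_*-t)\bigl(1+O(\ell^{\beta/4})\bigr).
\]
On $B_{3r}$, the bound \eqref{B1} gives $|\sigma-\bar\sigma|+|\hat u-\bar u|\le Cd^\alpha$.
Since $|\ell\del_\ell(\bar\sigma,\bar u)|\le C$, replacing $\ell$ by $c_*(t_*-t)$ and $c$ by $c_*$ causes an error $O(\ell^{\beta/4})=O(d^\alpha)$.
This proves (ii) on $B_{3r}$, with $K=\e^{\sigma_1}(r/c_*)^\beta$.
Outside $B_{3r}$, assertion (ii) only requires the boundedness of $\sigma$ and $u$, which follows from \eqref{B3}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We use the profile with $n=7$, for which $\beta<3/2$.
By \eqref{eq:data bounds} and Poincar\'e's inequality, we have for small $\eps$
\[
\|(\log\rho_{\rd,0}-\log\rho^\circ,u_0-u^\circ)\|_{\rH^{1,q}}\le C\eps^{3/q-1},\qquad\|\rho_{\rd,0}-\rho^\circ\|_{\rL^2}\le C\eps^{3/2}.
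\]
This proves (i).
For (ii), apply (i) to the constant states $(\bar\rho_\rd,0,\bar T,\eta,1-\eta,0)$ with $\eta\in(0,1)$, which satisfy Assumption~\ref{asu}, and let $\eta\to0$.
For (iii), fix data as in Theorem~\ref{thm:main} and add $\eta\in(0,1)$ to each mixing ratio.
By Proposition~\ref{prop:local}, the corresponding solutions converge uniformly to the imploding one on every interval $[0,\tau]$ with $\tau<t_*$ as $\eta\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHMZ:25}
F.~Brandt, M.~Hieber, L.~Ma, T.~Z\"ochling,
Moisture dynamics with phase changes coupled to heat-conducting, compressible fluids.
arXiv:2512.14931.

\bibitem{BCG:25}
T.~Buckmaster, G.~Cao-Labora, J.~G\'omez-Serrano,
Smooth imploding solutions for 3D compressible fluids.
{\it Forum Math. Pi}~{\bf 13} (2025), e6.

\bibitem{CT:07}
C.~Cao, E.S.~Titi,
Global well-posedness of the three-dimensional viscous primitive equations of large scale ocean and atmosphere dynamics.
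{\it Ann. of Math.~(2)}~{\bf 166} (2007), 245--267.

\bibitem{CGSS:23}
G.~Cao-Labora, J.~G\'omez-Serrano, J.~Shi, G.~Staffilani,
Non-radial implosion for compressible Euler and Navier-Stokes in $\mathbb{T}^3$ and $\R^3$.
arXiv:2310.05325.

\bibitem{CCSV:24}
J.~Chen, G.~Cialdea, S.~Shkoller, V.~Vicol,
Vorticity blowup in 2D compressible Euler equations.
arXiv:2407.06455.

\bibitem{CZHKTZ:15}
M.~Coti Zelati, A.~Huang, I.~Kukavica, R.~Temam, M.~Ziane,
The primitive equations of the atmosphere in presence of vapour saturation.
{\it Nonlinearity}~{\bf 28} (2015), 625--668.

\bibitem{DHP:07}
R.~Denk, M.~Hieber, J.~Pr\"uss,
Optimal $\rL^p$-$\rL^q$-estimates for parabolic boundary value problems with inhomogeneous data.
{\it Math. Z.}~{\bf 257} (2007), 193--224.

\bibitem{Don:74}
W.F.~Donoghue,
{\it Monotone Matrix Functions and Analytic Continuation}. Springer, 1974.

\bibitem{DKLT:25}
S.~Doppler, R.~Klein, X.~Liu, E.S.~Titi,
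Local well-posedness of a system coupling compressible atmospheric dynamics and a microphysics model of moisture in air.
{\it SIAM J. Math. Anal.}~{\bf 57} (2025), 5161--5188.

\bibitem{EN:00}
K.-J.~Engel, R.~Nagel,
{\it One-Parameter Semigroups for Linear Evolution Equations}. Springer, 2000.

\bibitem{GS:96}
W.W.~Grabowski, P.K.~Smolarkiewicz,
Two-time-level semi-Lagrangian modeling of precipitating clouds.
{\it Mon. Weather Rev.}~{\bf 124} (1996), 487--497.

\bibitem{GH:26}
Y.~Gu, X.~Huang,
Implosion for the three-dimensional full compressible Navier-Stokes equations.
arXiv:2612.07259.

\bibitem{Hil:76}
E.~Hille,
{\it Ordinary Differential Equations in the Complex Domain}. Wiley, 1976.

\bibitem{HK:18}
S.~Hittmeir, R.~Klein,
Asymptotics for moist deep convection~I: refined scalings and self-sustaining updrafts.
{\it Theor. Comput. Fluid Dyn.}~{\bf 32} (2018), 137--164.

\bibitem{HKLT:17}
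S.~Hittmeir, R.~Klein, J.~Li, E.S.~Titi,
Global well-posedness for passively transported nonlinear moisture dynamics with phase changes.
{\it Nonlinearity}~{\bf 30} (2017), 3676--3718.

\bibitem{HKLT:20}
S.~Hittmeir, R.~Klein, J.~Li, E.S.~Titi,
Global well-posedness for the primitive equations coupled to nonlinear moisture dynamics with phase changes.
{\it Nonlinearity}~{\bf 33} (2020), 3206--3236.

\bibitem{HKLT:23}
S.~Hittmeir, R.~Klein, J.~Li, E.S.~Titi,
Global well-posedness for the thermodynamically refined passively transported nonlinear moisture dynamics with phase changes.
{\it J. Nonlinear Sci.}~{\bf 33} (2023), Paper No.~65.

\bibitem{JT:20}
H.K.~Jenssen, C.~Tsikkou,
Multi-d isothermal Euler flow: existence of unbounded radial similarity solutions.
{\it Phys. D}~{\bf 410} (2020), 132511.

\bibitem{Kes:69}
E.~Kessler,
On the distribution and continuity of water substance in atmospheric circulations.
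{\it Meteorol. Monogr.}~{\bf 10} (1969), 1--84.

\bibitem{KM:06}
R.~Klein, A.~Majda,
Systematic multiscale models for deep convection on mesoscales.
{\it Theor. Comput. Fluid Dyn.}~{\bf 20} (2006), 525--551.

\bibitem{LSU:68}
O.A.~Ladyzhenskaya, V.A.~Solonnikov, N.N.~Ural'tseva,
{\it Linear and Quasi-linear Equations of Parabolic Type}. Amer. Math. Soc., 1968.

\bibitem{MZ:26}
L.~Ma, T.~Z\"ochling,
Moisture dynamics with phase changes in a compressible hydrostatic atmosphere.
arXiv:2606.08518.

\bibitem{MRRS:22a}
F.~Merle, P.~Rapha\"el, I.~Rodnianski, J.~Szeftel,
On the implosion of a compressible fluid I: smooth self-similar inviscid profiles.
{\it Ann. of Math.~(2)}~{\bf 196} (2022), 567--778.

\bibitem{MRRS:22b}
F.~Merle, P.~Rapha\"el, I.~Rodnianski, J.~Szeftel,
On the implosion of a compressible fluid II: singularity formation.
{\it Ann. of Math.~(2)}~{\bf 196} (2022), 779--889.

\bibitem{SWWZ:25}
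F.~Shao, S.~Wang, D.~Wei, Z.~Zhang,
Blow-up of the 3-D compressible Navier-Stokes equations for monatomic gases.
arXiv:2501.15701.

\end{thebibliography}

\end{document}
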